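\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\Prob{\mathbb{P}}
\def\EXP{\mathbb{E}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\brP{\bar P}
\def\cQ{\mathcal{Q}}
\newcommand{\wt}[2]{\langle #1\rangle_{#2}}

\begin{document}
\title[Local limit theorem without ellipticity]
{Local limit theorem for balanced random walks without ellipticity.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{RWRE, balanced environment, Green function, Local Limit Theorem,
environment viewed by the particle}
\subjclass[2020]{Primary: 60K37; Secondary: 60F05, 35B27}

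\begin{abstract}
We study nearest neighbor random walks in i.i.d.\ balanced environments on
$\Z^d$, $d\ge2$, assuming only that each coordinate direction is allowed with
positive probability. We prove a quenched Local Limit Theorem with error
$n^{-(d+1)/2+\eps}$ and show that the exponent $(d+1)/2$ cannot be increased.
We also prove that the environment viewed by the particle mixes at rate
$n^{-d/4+\eps}$ and that the quenched Central Limit Theorem holds with error
$n^{-1/2+\eps}$. Neither ellipticity nor a moment condition is required.
\end{abstract}

\maketitle

\section{Introduction.}

A random walk in a random environment on $\Z^d$ is called balanced if at every
site opposite steps are equally likely. Such a walk is a martingale, but in
general it is not reversible and its invariant measure is not explicit. Lawler
\cite{L} proved the quenched invariance principle for uniformly elliptic ergodic
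environments. For i.i.d.\ environments, Guo and Zeitouni \cite{GZ} replaced
uniform ellipticity by ellipticity, and Berger and Deuschel \cite{BD} removed
ellipticity altogether. The basic example covered by \cite{BD} is the one where
each site chooses a coordinate axis at random and the walker can leave the site
only along that axis. There a positive fraction of the sites cannot be entered
at all.

Much more is known under uniform ellipticity. Deuschel and Guo \cite{DeG}
obtained a Local Limit Theorem, and rates of convergence for independent
environments were found in \cite{AS, GPT, AFL, GT1, GT2}. In the setting of
\cite{BD}, the finest results we are aware of are the elliptic Harnack inequality
of Berger, Cohen, Deuschel and Guo \cite{BCDG} and the parabolic Harnack
inequality of Berger and Criens \cite{BC}. These papers also show that a
homogenization error of a fixed size is very unlikely. As far as we know, both the
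Local Limit Theorem and a polynomial rate of convergence have remained open for
this model.

In this paper we settle both questions for every environment law covered by
\cite{BD}. We obtain
\begin{itemize}
\item a quenched Local Limit Theorem whose error has the optimal exponent;
\item finiteness of all moments of the invariant density;
\item quenched mixing of the environment viewed by the particle, at a polynomial
rate;
\item a quenched Berry--Esseen bound with the optimal exponent.
\end{itemize}

Our results are analogs of those of Dolgopyat and Goldsheid \cite{DG} on walks on a
strip, and our proof resembles theirs in outline. They use Green functions of finite domains to turn spatial averages in a
fixed environment into a law of large numbers along the walk. This leads to a limit
theorem for mesoscopic intervals. They then split the time into a long stretch,
which is Gaussian at that resolution, and a short final stretch, which produces
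the invariant density. Their proof relies on an asymptotic formula for the Green
function and on a bounded invariant density, and we have neither.

Two observations allow us to proceed nevertheless. First, an upper bound
on the Green function and a coupling argument suffice to replace the long stretch
by a homogeneous walk, with an error which is small in total variation
(Proposition \ref{PrReplace}). Second, no rate is needed in this replacement. We
apply it only to remainders, on each scale in turn, and the remainders then decay
almost as fast as they would for the homogeneous walk. Iterations of this kind go
back to Avellaneda and Lin \cite{AL}. Armstrong, Fehrman and Lin \cite{AFL}
followed the heat kernel through the scales to construct the invariant density of
a uniformly elliptic diffusion, starting from a known algebraic rate. Here the
rate has to be produced along the way.

Section \ref{ScModel} describes the model, and Section \ref{ScResults} states the
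results. The Green function is estimated in Section \ref{ScGreen}. This gives a
law of large numbers in Section \ref{ScLLN} and a semilocal limit theorem in
Section \ref{ScSemi}. Section \ref{ScCouple} contains the coupling and the
replacement of the long stretch, and Section \ref{ScBoot} iterates the
replacement. Mixing is treated in Section \ref{ScMix}, and the proofs are
completed in Section \ref{ScLLT}. A connectivity lemma is deferred to Appendix
\ref{AppMeet}.

\section{The model and some preparatory facts.}
\label{ScModel}

\subsection{Notation.}
Throughout, $d\ge2$, $|x|$ is the Euclidean norm, $B_R=[-R,R]^d\cap\Z^d$, and
$\Lambda$ is the lattice of points of $\Z^d$ whose coordinates have an even sum.
We put $\wt{x}{n}=1+|x|/\sqrt n$, so that
$\wt{x+y}{n}\le\wt{x}{n}\wt{y}{n}$.

Kernels act on functions from the left and on measures from the right. For a
signed measure $\mu$ let $|\mu|_1=\sum_x|\mu(x)|$. The \emph{overlap} of two
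non-negative measures is $|\mu\wedge\nu|_1$. It is superadditive in the pair
$(\mu,\nu)$, and it does not decrease when a Markov kernel is applied to both
measures. A \emph{grid of mesh} $r\in\mathbb N$ is a partition $\cQ$ of $\Z^d$
into the cubes $x+rz+[0,r)^d$, $z\in\Z^d$, with $x\in\Z^d$ fixed. We write
$|\mu|_\cQ=\sum_{Q\in\cQ}|\mu(Q)|$. The constants $c,C$ are non-random and may
change from line to line.

\subsection{The model.}
The environment $\omega=(\omega_x)_{x\in\Z^d}$ consists of i.i.d.\ probability
vectors $\omega_x=(\omega_x(1),\dots,\omega_x(d))$. Its law is $\bP$, with
expectation $\bE$ and $L^p$ norms $\|\cdot\|_p$. The shifts are
$(\tau_x\omega)_y=\omega_{x+y}$. Our only assumption is
\begin{equation}\label{Genuine}
\bP(\omega_0(i)>0)>0\quad\text{for } i=1,\dots,d.
\end{equation}
Given $\omega$, the walk $X_n$ is the Markov chain with kernel
\[
P(x,x\pm e_i)=\omega_x(i)/2 .
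\]
Its law and expectation, when $X_0=x$, are $\Prob_x$ and $\EXP_x$. Both $X_n$ and
$|X_n|^2-n$ are martingales. By the inequalities of Doob and Azuma, in every
environment
\begin{equation}\label{Azuma}
\Prob_x\Big(\max_{k\le n}|X_k-x|\ge t\Big)\le
\min\Big(\frac n{t^2},\ 2d\,e^{-t^2/(2dn)}\Big),
\qquad \EXP_x\wt{X_k-x}{n}^q\le C_q\Big(1+\frac kn\Big)^{q/2}.
\end{equation}
These bounds remain true if different balanced kernels are used at different times.

\subsection{The homogenized walk.}
We use one result from the theory of random environments.

\begin{theorem}[Berger--Deuschel \cite{BD}]\label{ThBD}
Under \eqref{Genuine}, for almost every $\omega$ the process
$X_{\lfloor nt\rfloor}/\sqrt n$ converges under $\Prob_0$ to a Brownian motion
whose covariance matrix is non-random and non-degenerate.
\end{theorem}

By \eqref{Azuma} the second moments converge as well. Different coordinates of
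$X_n$ are uncorrelated, and
$\EXP_0(X_n\cdot e_i)^2=\sum_{k<n}\EXP_0\,\omega_{X_k}(i)$. So the covariance
matrix is $\mathrm{diag}(a_1,\dots,a_d)$, with $a_i>0$ and $\sum_ia_i=1$. Moreover,
the functions $b_i(x)=\omega_x(i)-a_i$ satisfy
\begin{equation}\label{SoftLLN}
\frac1n\sum_{k<n}P^kb_i(x)\to0\quad\text{a.s., for every }x.
\end{equation}

The \emph{homogenized walk} has kernel $\brP(x,x\pm e_i)=a_i/2$. Set
$p_n(x)=\brP^n(0,x)$ and
\[
D_if(x)=\tfrac12\big(f(x+e_i)+f(x-e_i)\big)-\brP f(x),\qquad
\nabla_uf(x)=f(x+u)-f(x).
\]
Since $\sum_ib_i=0$,
\begin{equation}\label{PminusP}
(P-\brP)f=\sum_ib_i\,D_if .
\end{equation}
For fixed $q$, fixed $u_1,\dots,u_j\in\Lambda$ with $j\ge0$, and $k\in\{0,1\}$, we
have the classical estimate
\begin{equation}\label{Kernel}
|\nabla_{u_1}\cdots\nabla_{u_j}D_i^k\,p_n(x)|\le
Cn^{-(d+j+2k)/2}\,\wt{x}{n}^{-q}.
\end{equation}
It follows by Fourier inversion and integration by parts. Indeed,
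$|\sum_ia_i\cos\theta_i|$ equals $1$ only at $0$ and $(\pi,\dots,\pi)$, both maxima
are non-degenerate, and the symbols of $\nabla_u$ and $D_i$ vanish at these points
to the first and the second order respectively. We also recall
\cite[Chapter 2]{LL} that if $x_1+\dots+x_d$ has the parity of $n$, then
\begin{equation}\label{ClassLLT}
p_n(x)=2\prod_{i=1}^d\frac{e^{-x_i^2/(2a_in)}}{\sqrt{2\pi a_in}}+O(n^{-d/2-1}).
\end{equation}
For other $x$ we have $p_n(x)=0$.

\subsection{Estimates on the environment.}
Events $E_n$ hold \emph{with overwhelming probability} (w.o.p.) if
$\bP(E_n^c)=O(n^{-q})$ for every $q$. By stationarity, polynomially many
translates of such events then hold simultaneously w.o.p. We use this without
comment.

We write $\xi_n\prec c_n$ if $\|\xi_n\|_p\le C_{p,\eps}n^\eps c_n$ for all
$p<\infty$ and $\eps>0$. Such bounds can be multiplied. They are also inherited by
the maximum of polynomially many variables which satisfy them uniformly. If
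$\xi_n\prec c_n$, then for each $\eps$ we have $|\xi_n|\le n^\eps c_n$ w.o.p. The
converse holds when $|\xi_n|/c_n\le Cn^C$ in all environments.

Let $Z$ depend on finitely many $\omega_y$, and let $Z^y$ be its value after
$\omega_y$ is replaced by an independent copy. Revealing the sites one at a time
and applying the inequalities of Burkholder, Minkowski and Jensen gives the
Efron--Stein type bound
\begin{equation}\label{ES}
\|Z-\bE Z\|_p\le C_p\Big(\sum_y\|Z-Z^y\|_p^2\Big)^{1/2},\qquad p\ge2 .
\end{equation}

\section{The results.}
\label{ScResults}

Condition \eqref{Genuine} is assumed from now on.

\begin{theorem}\label{ThLLT}
{\bf (Local Limit Theorem)}
(a) The limit
\[
\rho(y)=\lim_{n\to\infty}\sum_xP^n(x,y)
\]
exists almost surely and in every $L^p$, $p<\infty$. It satisfies $\rho P=\rho$ and
$\bE\rho(y)=1$.

(b) For each $\eps>0$ there is a random variable $N_\eps$, with finite moments of
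all orders, such that for $n\ge N_\eps$, $x\in B_n$ and $y\in\Z^d$
\begin{equation}\label{LLT}
\big|P^n(x,y)-\rho(y)\,p_n(y-x)\big|\le
n^{-(d+1)/2+\eps}\,\wt{y-x}{n}^{-d-2}.
\end{equation}

(c) If $\omega_0$ is not almost surely constant, then almost surely
\[
\limsup_{n\to\infty}\ n^{(d+1)/2}\max_y|P^n(0,y)-\rho(y)p_n(y)|>0 .
\]
\end{theorem}

The local limit theorems of \cite{DeG} and \cite{AFL} require uniform ellipticity.
The first has no rate, and the second has a small algebraic one. To our knowledge
the exponent in \eqref{LLT} is new even for uniformly elliptic environments.

\begin{remark}
The error in \eqref{LLT} is additive, and it cannot be made proportional to
$\rho(y)$. In the random axis example there are pairs of neighbors $y,y'$ which
communicate with each other but cannot be entered from outside. At such a site
$\rho(y)=0$, while $P^{2n}(y,y)>0$ for all $n$.
\end{remark}

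\begin{theorem}\label{ThMix}
{\bf (Mixing of the environment viewed by the particle)}
Let $\Psi$ be a bounded measurable function of $\omega$. Then almost surely
\[
\EXP_0\Psi(\tau_{X_n}\omega)\to\bE\big(\rho(0)\Psi\big).
\]
If $\Psi$ depends on finitely many sites, then the difference is almost surely
$O(n^{-d/4+\eps})$ for each $\eps>0$.
\end{theorem}

The exponent $d/4$ is the one found by Guo and Tran \cite{GT1} for uniformly
elliptic environments.

\begin{theorem}\label{ThBE}
{\bf (Effective CLT)}
Let $\mathcal N$ be a centered Gaussian vector with covariance matrix
$\mathrm{diag}(a_1,\dots,a_d)$. Almost surely, for each $\eps>0$,
\[
\sup_H\big|\Prob_0(X_n/\sqrt n\in H)-\Prob(\mathcal N\in H)\big|
=O(n^{-1/2+\eps}),
\]
where $H$ runs over all half-spaces of $\R^d$.
\end{theorem}

The exponent $1/2$ cannot be increased, because $X_n\cdot e_1$ has an atom of size
at least $c/\sqrt n$.

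\section{The Green Function.}
\label{ScGreen}

In this section we bound the Green function of a box by the Alexandrov argument.
The discrete form of this argument is found in \cite{KT}. The idea of waiting
until the walker has used all the axes, and the next lemma, are from \cite{BD}. We
include the short proofs.

Let $T_i$ be the first $k\ge1$ with $X_k-X_{k-1}=\pm e_i$, and let
\[
t(z)=\min\big\{t\ge1:\ \Prob_z(\max_iT_i\le t)\ge1/2\big\}.
\]
The event $\{t(z)\le t\}$ depends only on the environment in $z+B_t$.

\begin{lemma}\label{LmAxes}
$\bP(t(0)>n)\le Ce^{-cn^{1/3}}$.
\end{lemma}

\begin{proof}
Consider the law of the walk averaged over $\omega$. When a site is visited for
the first time, the axis of the next step is independent of the past and equals
$i$ with probability $\bE\omega_0(i)>0$. So the first departures from the first
$m$ distinct sites miss some axis with probability at most $de^{-cm}$.

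If fewer than $m$ sites are visited before time $n$, then the walker has not left
the Euclidean ball of radius $m$. From any point and in any environment, the mean
exit time from this ball is at most $(m+1)^2$. By the Markov property the last event
has probability at most $Ce^{-cn/m^2}$. Taking $m=\lceil n^{1/3}\rceil$ gives
$\bE\,\Prob_0(\max_iT_i>n)\le Ce^{-cn^{1/3}}$, and Markov's inequality finishes
the proof.
\end{proof}

Let $G_R(x,y)$ be the expected number of visits to $y$ before the walk started at
$x$ leaves $B_R$.

\begin{lemma}\label{LmGreen}
Suppose that $t(z)\le R$ for all $z\in B_R$. Let $f\ge0$ and
$F(z)=\sum_{k<t(z)}P^kf(z)$. Then
\[
\max_x\sum_yG_R(x,y)f(y)\le CR\Big(\sum_{z\in B_R}F(z)^d\Big)^{1/d}.
\]
\end{lemma}

\begin{proof}
The function $u=G_Rf$ vanishes outside $B_R$ and satisfies $u-Pu\le f$ on the
whole of $\Z^d$. Let $U=\max u$, and for $z\in B_R$ let
\[
I(z)=\{\beta\in\R^d:\ u(x)\le u(z)+\beta\cdot(x-z)\text{ for all }x\in B_{2R}\}.
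\]
If $\sum_i|\beta_i|<U/(3R)$, then the maximum of $u(x)-\beta\cdot x$ over $B_{2R}$
is attained at a point where $u>0$. Hence the sets $I(z)$ cover a set of volume
$c(U/R)^d$.

Fix $z\in B_R$ and put $t=t(z)$. For $\beta\in I(z)$ the variable
$u(z)+\beta\cdot(X_t-z)-u(X_t)$ is non-negative under $\Prob_z$, and its mean is
$u(z)-P^tu(z)\le F(z)$. So if $v$ is the difference of two elements of $I(z)$, then
$\EXP_z|v\cdot(X_t-z)|\le2F(z)$.

On the other hand, $|v\cdot(X_k-z)|$ is a submartingale, and the sign of the step
made at time $T_i$ is symmetric given the past. Since $|s+v_i|+|s-v_i|\ge2|v_i|$
for all real $s$,
\[
\EXP_z|v\cdot(X_t-z)|\ge\EXP_z|v\cdot(X_{T_i\wedge t}-z)|
\ge|v_i|\,\Prob_z(T_i\le t)\ge|v_i|/2 .
\]
Thus $I(z)$ has volume at most $(4F(z))^d$. It remains to sum over $z$.
\end{proof}

\section{Environment viewed by the particle: the Law of Large Numbers.}
\label{ScLLN}

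Lemma \ref{LmGreen} bounds time averages by spatial averages, and spatial averages
are concentrated. This allows us to strengthen \eqref{SoftLLN}. Estimates of this
type were obtained in \cite{BCDG, BC}.

\begin{lemma}\label{LmLLN}
For each $\eta>0$ and each $i$, w.o.p.\ $\ \big|\sum_{k<n}P^kb_i(0)\big|\le\eta n$.
\end{lemma}

\begin{proof}
Fix large $L$ and $M$. Put $R=\lceil L\sqrt n\rceil$ and
$f=|M^{-1}\sum_{j<M}P^jb_i|\le1$. Shifting the range of summation by $j<M$ changes
$\sum_{k<n}P^kb_i(0)$ by at most $2M$. So by \eqref{Azuma}
\begin{equation}\label{LLN1}
\Big|\sum_{k<n}P^kb_i(0)\Big|\le2M+\sum_{k<n}P^kf(0)\le2M+\frac n{L^2}+G_Rf(0).
\end{equation}
Let $F$ be as in Lemma \ref{LmGreen}. We have $F(0)\le t(0)$, and $F(0)\to0$
almost surely as $M\to\infty$, by \eqref{SoftLLN}. Given $\delta>0$, we can
therefore choose $M$ with $\bE F(0)^d\le\delta^d$.

Let $Z=\sum_{z\in B_R}F(z)^d\,1_{t(z)\le R^{1/4}}$. The term with index $z$ depends
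only on the environment in $z+B_{R^{1/4}+M}$, and its moments are bounded uniformly
in $R$. Hence \eqref{ES} gives $\|Z-\bE Z\|_p\le C_{p,M}R^{3d/4}$, and so
$Z\le C\delta^dR^d$ w.o.p. By Lemma \ref{LmAxes}, w.o.p.\ $t(z)\le R^{1/4}$ for all
$z\in B_R$. Now Lemma \ref{LmGreen} yields $G_Rf(0)\le C\delta L^2n$. It remains to
choose first $L$ and then $\delta$ in \eqref{LLN1}.
\end{proof}

\section{Semilocal Limit Theorem.}
\label{ScSemi}

The next lemma holds in every environment. We shall apply it twice: now with Lemma
\ref{LmLLN}, and in Section \ref{ScMix} with a sharp bound. Given $n$, let
\[
S(h)=\max\Big\{\Big|\sum_{j<h'}P^jb_i(z)\Big|:\ h'\le h,\ z\in B_n,\ i\le d\Big\}.
\]

\begin{lemma}\label{LmSmooth}
For $1\le m\le n$
\[
\big|(P^n-\brP^n)\brP^m(0,\cdot)\big|_1\le
Cnm^{-3/2}\sum_{l\ge0:\ 2^l\le2n}2^{-l/2}S(2^l).
\]
\end{lemma}

\begin{proof}
Let $|f|\le1$. By \eqref{PminusP},
\[
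(P^n-\brP^n)\brP^mf(0)=\sum_i\sum_{k<n}\EXP_0\big(b_i(X_k)\,\phi_{i,k}(X_k)\big),
\qquad\phi_{i,k}=D_i\brP^{\,m+n-1-k}f .
\]
Fix $i$ and put $Y_k=\phi_{i,k}(X_k)$. By \eqref{Kernel}, $|\phi_{i,k}|\le C/m$, and
$\phi_{i,k}$ has Lipschitz constant $Cm^{-3/2}$ on each coset of $\Lambda$. For
$j\le k$ we have $\phi_{i,j}=\brP^{k-j}\phi_{i,k}$. Thus $Y_j$ is an average of values
of $\phi_{i,k}$ on the coset which contains $X_k$, and
\[
\EXP_0|Y_k-Y_j|\le Cm^{-3/2}\sqrt{k-j}.
\]

Let $J$ be the least integer with $2^J\ge n$, and let $k_l=2^l\lfloor k/2^l\rfloor$.
Then
\[
Y_k=Y_0+\sum_{l<J}(Y_{k_l}-Y_{k_{l+1}}).
\]
For a fixed $l$, divide $[0,n)$ into at most $2n2^{-l}$ blocks on which $k_l$ is
constant. On each block $Y_{k_l}-Y_{k_{l+1}}$ does not depend on $k$ and is known at
the start of the block. By the Markov property the block contributes at most
$Cm^{-3/2}2^{l/2}S(2^l)$. Finally, $Y_0$ contributes at most
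$CS(2^J)/m\le Cnm^{-3/2}2^{-J/2}S(2^J)$.
\end{proof}

\begin{proposition}\label{PrSemi}
For all $\delta,\eta\in(0,1)$, w.o.p.\ $|P^n(0,\cdot)-p_n|_\cQ\le\eta$ for all grids
$\cQ$ of mesh at least $\delta\sqrt n$.
\end{proposition}

\begin{proof}
Fix a small $\kappa>0$. Put $m=\lceil\kappa n\rceil$, $t=\kappa^{1/4}\sqrt n$ and
$\mu=P^n(0,\cdot)$. For each $\gamma>0$, Lemma \ref{LmLLN} shows that w.o.p.\
$S(h)\le\min(h,\gamma n)$ for all $h\le2n$. The bound of Lemma \ref{LmSmooth} is then
at most $C\kappa^{-3/2}\sqrt\gamma$. So w.o.p.
\begin{equation}\label{Semi1}
|\mu\brP^m-p_{n+m}|_1\le\kappa .
\end{equation}

Let $V_t$ be the set of sites within distance $t$ of a cube of $\cQ$ other than
their own. By \eqref{Kernel}, $p_{n+m}(V_{2t})\le C\kappa^{1/4}/\delta$. Applying
\eqref{Azuma} twice, we get
\[
|\mu-\mu\brP^m|_\cQ\le2\mu(V_t)+\frac{2m}{t^2}
\le2\mu\brP^m(V_{2t})+\frac{4m}{t^2}\le\frac{C\kappa^{1/4}}\delta .
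\]
The same bound holds with $p_n$ in place of $\mu$. Together with \eqref{Semi1} this
proves the claim if $\kappa$ is small.
\end{proof}

\section{Coupling of two walkers.}
\label{ScCouple}

\subsection{A uniform overlap.}
Proposition \ref{PrSemi} lets us bring two walkers close to each other. We now show
that they can be made to meet. Oscillation inequalities of this nature were proved
by multiscale couplings in \cite{BCDG, BC}. We give a direct proof of the form which
we need. Its point is that the probability lost in descending one scale is recovered
by making two attempts on the lower scale.

\begin{proposition}\label{PrOverlap}
There are $s>0$ and $K_1\in\mathbb N$ such that, w.o.p.\ as $r\to\infty$, the measures
$P^{K_1r^2}(y,\cdot)$ and $P^{K_1r^2}(z,\cdot)$ have overlap at least $s$ for all
$y,z\in B_r$ with $y-z\in\Lambda$.
\end{proposition}

\begin{proof}
Let $L_0$ be the constant of Lemma \ref{LmMeet}. Using \eqref{Azuma} and
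\eqref{Kernel}, choose integers $K$, $L\ge L_0$ and $\Theta\ge8$, in this order, so
that for all $r\ge1$:
\begin{itemize}
\item[(a)] $|\brP^n(y,\cdot)-\brP^n(z,\cdot)|_1\le0.01$ if $n\ge Kr^2/2$,
$y-z\in\Lambda$, and $y,z$ lie in one cube of side $r$;
\item[(b)] in any environment, the walker moves farther than $Lr/2$ during $Kr^2$
steps with probability at most $0.01$;
\item[(c)] $\brP^n(y,x+B_{6Lr})\le0.01$ for all $x,y$ if $n\ge K(\Theta r)^2/2$.
\end{itemize}
The number $s\in(0,0.05]$ will be chosen last.

For a cube $Q$ of side $r$ let $Q^+=Q+B_{Lr}$, and let $P_Q$ be the kernel of the
walk killed on leaving $Q^+$. Call $Q$ \emph{good} if $P_Q^{Kr^2}(y,\cdot)$ and
$P_Q^{Kr^2}(z,\cdot)$ have overlap at least $s$ for all $y,z\in Q$ with
$y-z\in\Lambda$. Otherwise call it \emph{bad}. This depends only on the environment
in $Q^+$.

Let $\cQ$ be a grid of mesh $r$, and let $\hat Q$ be a cube of side
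$\hat r=\Theta r$. Put $n_1=Kr^2$ and $n_2=K\hat r^2-2Kr^2$. We claim that $\hat Q$
is good provided that
\begin{itemize}
\item[(i)] no two bad cubes $Q_1,Q_2\in\cQ$ which meet $\hat Q^+$ have
$Q_1^+\cap Q_2^+=\emptyset$;
\item[(ii)] $|P^n(x,\cdot)-\brP^n(x,\cdot)|_\cQ\le0.01$ for $x\in\hat Q^+$ and
$n\in\{n_1,n_2\}$.
\end{itemize}

Consider the cubes $Q\in\cQ$ which meet $\hat Q+B_{L\hat r/2}$. Call such a cube
\emph{safe} if all cubes of $\cQ$ which meet $Q^+$ are good. By (i), those which are
not safe lie in one translate of $B_{6Lr}$.

First let $y,z$ belong to a safe cube $Q$, with $y-z\in\Lambda$. Put
$\mu=P_Q^{n_1}(y,\cdot)$ and $\nu=P_Q^{n_1}(z,\cdot)$. These measures live on the
same coset of $\Lambda$, and by (a), (b) and (ii)
\begin{equation}\label{CubeOv}
\sum_{Q'\in\cQ}\min\big(\mu(Q'),\nu(Q')\big)\ge0.95 .
\end{equation}
Since $Q$ is good, there is a measure $\sigma\le\mu\wedge\nu$ of mass $s$. Removing
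it from $\mu$ and $\nu$ lowers the sum in \eqref{CubeOv} by $s$. So a mass $0.9$ of
$\mu-\sigma$ can be paired with an equal mass of $\nu-\sigma$ in such a way that
paired points lie in a common good cube. After $n_1$ further steps the paired masses
have overlap at least $0.9s$. By (b), the common part $\sigma$ keeps mass at least
$0.99s$ during these steps if we discard the paths which move farther than $Lr/2$.
All the paths used here stay in $\hat Q^+$. Hence $P_{\hat Q}^{2n_1}(y,\cdot)$ and
$P_{\hat Q}^{2n_1}(z,\cdot)$ have overlap at least $1.8s$.

Now let $y,z\in\hat Q$, with $y-z\in\Lambda$. Run both walks for $n_2$ steps,
discarding the paths which move farther than $L\hat r/2$. The two resulting measures
again satisfy \eqref{CubeOv}. By (c) and (ii), the cubes which are not safe
contribute at most $0.02$ to this sum. After $2n_1$ further steps the overlap is
therefore at least $0.93\cdot1.8s\ge s$. The claim is proved.

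Let $r_k=\Theta^kr_0$, and let $\pi_k$ be the probability that a cube of side $r_k$
is bad. By independence and Proposition \ref{PrSemi},
\[
\pi_{k+1}\le C_0\pi_k^2+\chi(r_k),
\]
where $\chi(r)=O(r^{-q})$ for all $q$. Neither $C_0$ nor $\chi$ depends on $s$ or
$r_0$.

By Lemma \ref{LmMeet}, with probability tending to $1$ as $r_0\to\infty$, all the
overlaps in the definition of a good cube of side $r_0$ are positive. So we can choose
first $r_0$ and then $s$ in such a way that $\pi_0\le1/(2C_0)$ and
$\chi(r)\le1/(4C_0)$ for $r\ge r_0$. By induction $\pi_k\le1/(2C_0)$ and
$\pi_{k+1}\le\pi_k/2+\chi(r_k)$, so $\pi_k\to0$. Given $q$, we then have
$\pi_{k+1}\le\Theta^{-q}\pi_k/2+\chi(r_k)$ for large $k$, whence
$\pi_k=O(r_k^{-q})$.

For large $r$ the box $B_r$ lies in a cube of side $r_k\in[r,3\Theta r]$. The
proposition follows with $K_1=9K\Theta^2$.
\end{proof}

\begin{corollary}\label{CrCont}
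For each $\eta>0$ there is $\delta>0$ such that w.o.p.\
$|P^n(y,\cdot)-P^n(z,\cdot)|_1\le\eta$ for all $y,z\in B_{\delta\sqrt n}$ with
$y-z\in\Lambda$.
\end{corollary}

\begin{proof}
Let $r=\lfloor\delta\sqrt n\rfloor$, and let $J,M\ge2$ be integers. We couple the
walks in stages $j=0,\dots,J-1$, of lengths $K_1(M^jr)^2$. In each stage we use a
maximal coupling of the endpoints, and walkers which have met stay together.

W.o.p.\ Proposition \ref{PrOverlap} applies on all $J$ scales. Then stage $j$
succeeds with probability at least $s$ if both walkers begin it in $B_{M^jr}$. By
\eqref{Azuma}, this condition fails with probability at most $CK_1/M^2$. So the
walkers fail to meet with probability at most $(1-s)^J+CJK_1/M^2$. Choose $J$ and
then $M$ to make this less than $\eta/2$. Then choose $\delta$ so that the total
length of the stages is at most $n$.
\end{proof}

\subsection{Replacement of the long stretch.}
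Put
\[
\Delta_{m,n}=P^{m+n}-\brP^mP^n .
\]

\begin{proposition}\label{PrReplace}
Fix $A\ge1$ and $\eta>0$. Then w.o.p., for all $m\in[n,An]$ and $x\in B_{An}$,
\[
\sum_y|\Delta_{m,n}(x,y)|\,\wt{y-x}{n}^{d+2}\le\eta .
\]
\end{proposition}

\begin{proof}
By \eqref{Azuma}, the same sum with exponent $2d+4$ is bounded by a constant
depending on $A$. In view of the Cauchy--Schwarz inequality, it suffices to prove
the statement without the weight.

Take $\delta$ from Corollary \ref{CrCont} and a grid $\cQ$ of mesh
$\lfloor\delta\sqrt n\rfloor$. The measures $\mu=P^m(x,\cdot)$ and
$\bar\mu=\brP^m(x,\cdot)$ live on the same coset of $\Lambda$, inside $B_{2An}$.
Pairing their masses within each cube, we get w.o.p.
\[
|(\mu-\bar\mu)P^n|_1\le|\mu-\bar\mu|_\cQ+\eta .
\]
By Proposition \ref{PrSemi} the right side is at most $2\eta$ w.o.p.
\end{proof}

\section{Passing from one scale to the next.}
\label{ScBoot}

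For $w:\Z^d\to\R$ define
\[
\|w\|_{(n)}=n^{d/2}\sup_x\wt{x}{n}^{d+2}|w(x)|,\qquad
[w]_n=\sum_x\wt{x}{n}^2|w(x)|.
\]
We use the first norm for functions and the second for measures. The second is
non-increasing in $n$. By \eqref{Azuma} and \eqref{Kernel}, in every environment and
for $N\ge n$,
\begin{equation}\label{Norms}
\begin{gathered}
|w|_1\le C\|w\|_{(n)},\qquad\|p_n\|_{(n)}\le C,\qquad
\|w\|_{(N)}\le(N/n)^{d/2}\|w\|_{(n)},\\
\|P^kw\|_{(n)}\le C(1+k/n)^{d/2+1}\|w\|_{(n)},\qquad[wP^n]_n\le C[w]_n .
\end{gathered}
\end{equation}

\begin{lemma}\label{LmStep}
There is a constant $C_*$ with the following property. Fix an even integer $A\ge4$.
Then w.o.p., as $n\to\infty$ through even values, every $w$ supported in
$\Lambda\cap B_n$ satisfies:

(a) there is a number $\alpha$ with $|\alpha|\le C_*\|w\|_{(n)}$ such that
\[
\|P^{(A-1)n}w-\alpha\,p_{An}\|_{(An)}\le C_*A^{-1/2}\|w\|_{(n)};
\]

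(b) if $\sum_xw(x)=0$ and $\sum_xxw(x)=0$, then
$[wP^{(A-1)n}]_{An}\le C_*A^{-1}[w]_n$.
\end{lemma}

\begin{proof}
In this proof the constants $C$ do not depend on $A$.

(a) Put $m=(A-2)n$, $h=P^nw$ and $\alpha=\sum_yh(y)$. Then $h$ is supported in
$\Lambda$, $\|h\|_{(n)}\le C\|w\|_{(n)}$, and
\[
P^{(A-1)n}w=\brP^mh+\Delta_{m,n}w .
\]
The last term vanishes outside $B_{An}$. Proposition \ref{PrReplace} with
$\eta=A^{-(d+1)/2}$ shows that its norm $\|\cdot\|_{(An)}$ is at most
$A^{-1/2}\|w\|_{(n)}$. Next,
\[
\brP^mh(x)-\alpha p_m(x)=\sum_y\big(p_m(x-y)-p_m(x)\big)h(y).
\]
By \eqref{Kernel}, the terms with $|y|\le\sqrt m$ contribute at most
\[
Cm^{-(d+1)/2}\wt{x}{m}^{-d-2}\sum_y|y||h(y)|
\le CA^{-1/2}m^{-d/2}\wt{x}{m}^{-d-2}\|h\|_{(n)} .
\]
For $|y|>\sqrt m$ we have
$|h(y)|\le CA^{-1}m^{-d/2}\wt{y}{m}^{-d-2}\|h\|_{(n)}$. We bound the two values of
$p_m$ separately and use
\[
\sum_y\wt{x-y}{m}^{-d-2}\wt{y}{m}^{-d-2}\le Cm^{d/2}\wt{x}{m}^{-d-2}.
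\]
These terms then obey the same bound with $A^{-1}$ in place of $A^{-1/2}$. Since
$An/2\le m\le An$,
\[
\|\brP^mh-\alpha p_m\|_{(An)}\le CA^{-1/2}\|h\|_{(n)} .
\]
The same computation with $h=p_{2n}$ gives $\|p_{An}-p_m\|_{(An)}\le CA^{-1/2}$.
This proves (a).

(b) Now put $m=(A-1)n/2\in[n,An]$, so that
\[
wP^{(A-1)n}=w\brP^mP^m+w\Delta_{m,m}.
\]
By Proposition \ref{PrReplace}, w.o.p.\ $[w\Delta_{m,m}]_m\le A^{-1}[w]_n$. In view
of \eqref{Norms}, it remains to show that $[w\brP^m]_m\le C(n/m)[w]_n$.

Fix a basis $u_1,\dots,u_d$ of the lattice $\Lambda$. For $x=\sum_jt_ju_j\in\Lambda$
let
\[
\nu_x=\delta_x-\delta_0-\sum_jt_j(\delta_{u_j}-\delta_0).
\]
The assumptions on $w$ give $w=\sum_xw(x)\nu_x$. The measure $\nu_x$ is a signed sum
of at most $C|x|^2$ second differences $\nabla_{u_j}\nabla_{u_k}\delta_z$ with
$|z|\le C|x|$. So for $|x|\le\sqrt m$, \eqref{Kernel} gives
$[\nu_x\brP^m]_m\le C|x|^2/m$. For $|x|>\sqrt m$ we estimate the terms in the
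definition of $\nu_x$ separately and get
\[
[\nu_x\brP^m]_m\le C\wt{x}{m}^2+C|x|/\sqrt m\le C|x|^2/m .
\]
Summation over $x$ completes the proof.
\end{proof}

Because $C_*$ does not depend on $A$, iterating the lemma costs only an arbitrarily
small power of $n$. Denote
\[
v_n(x)=P^n(x,0),\qquad\rho_n=\sum_xv_n(x).
\]
By stationarity $\bE\rho_n=1$. By \eqref{Azuma}, in every environment
\begin{equation}\label{Trivial}
\rho_n\le C\|v_n\|_{(n)}\le Cn^{d/2}.
\end{equation}

\begin{proposition}\label{PrHeat}
We have
\[
\max_xP^n(x,0)\prec n^{-d/2},\qquad\rho_n\prec1,\qquad
|D_iP^n(0,\cdot)|_1\prec n^{-1}.
\]
\end{proposition}

\begin{proof}
Put $\mu_n=D_iP^{n-1}(0,\cdot)$. The measure $D_i(0,\cdot)$ has zero mass and zero
first moment. Since the walk is balanced, the same is true of $\mu_n$. Also
$[\mu_n]_n\le C$ in every environment. For even $n$, both $v_n$ and $\mu_n$ are
supported in $\Lambda\cap B_n$.

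Fix a small $\eps>0$. If $A$ is large enough, Lemma \ref{LmStep} shows that w.o.p.
\[
\|v_{An}\|_{(An)}\le A^\eps\|v_n\|_{(n)},\qquad
[\mu_{An}]_{An}\le A^{-1+\eps}[\mu_n]_n .
\]
Let $n=A^k$. W.o.p.\ these inequalities hold on all the scales $A^j$ with
$\eps k\le j<k$. On the first of these scales we use \eqref{Trivial} and the bound
$[\mu_{A^j}]_{A^j}\le C$. This gives, w.o.p.,
\[
\|v_n\|_{(n)}\le n^{C\eps},\qquad[\mu_n]_n\le n^{-1+C\eps},
\]
where $C$ depends only on $d$. Both $\max_xv_n(x)$ and $|\mu_n|_1$ are
non-increasing in $n$, so the first and the third claims follow for all $n$. The
second follows from the first, since by \eqref{Azuma} the sites with
$|x|>n^{1/2+\eps}$ contribute $O(1)$ to $\rho_n$.
\end{proof}

\section{Environment viewed by the particle: Mixing.}
\label{ScMix}

Proposition \ref{PrHeat} controls the effect of resampling one site. We turn this
into decay of fluctuations in the manner of \cite{GNO, GT1}.

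\begin{lemma}\label{LmSens}
Let $|\psi|\le1$, and suppose that $\psi(x)$ depends only on the environment in
$x+B_\ell$, with $\ell$ fixed. Put $g_n=P^n\psi$. Suppose that for some $\beta\ge0$
\begin{equation}\label{Hyp}
D_ig_n(y)\prec n^{-1-\beta}\quad\text{uniformly in $y$ and $i$.}
\end{equation}
Then
\[
g_n(0)-\bE g_n(0)\prec n^{-d/4}+n^{-1-\beta}.
\]
Condition \eqref{Hyp} always holds with $\beta=0$, and in this case the constants
depend on $\psi$ only through $\ell$.
\end{lemma}

\begin{proof}
The last sentence follows from Proposition \ref{PrHeat} and the computation below.
Mark by a prime the objects obtained after $\omega_y$ is resampled. The function
$(P-P')f$ vanishes away from $y$, and at $y$ it equals
$\sum_i(\omega_y(i)-\omega'_y(i))D_if(y)$. From
\[
g_n-g_n'=P^n(\psi-\psi')+\sum_{k<n}P^k(P-P')g'_{n-1-k}
\]
we therefore get
\[
|g_n(0)-g_n'(0)|\le2P^n(0,y+B_\ell)+\sum_{k<n}P^k(0,y)\sum_i|D_ig'_{n-1-k}(y)| .
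\]
Use Proposition \ref{PrHeat} for $|y|\le k^{1/2+\eps'}$, with $\eps'$ small, and
\eqref{Azuma} for the other $y$. This gives
\[
\Big(\sum_y\|P^k(0,y)\|_{2p}^2\Big)^{1/2}\le C_{p,\eps}(k+1)^{-d/4+\eps}.
\]
By \eqref{ES} and the inequalities of H\"older and Minkowski,
\[
\|g_n(0)-\bE g_n(0)\|_p\le C\sum_{k<n}(k+1)^{-d/4+\eps}(n-k)^{-1-\beta+\eps}.
\]
Splitting the sum at $k=n/2$, we bound it by $Cn^{3\eps}(n^{-d/4}+n^{-1-\beta})$.
\end{proof}

\begin{proposition}\label{PrMix}
Let $\Psi$ be bounded and depend on finitely many sites, and let
$\psi(x)=\Psi(\tau_x\omega)$. Then the limit $\bar\Psi=\lim_n\bE(\rho_n\Psi)$ exists,
and $P^n\psi(0)-\bar\Psi\prec n^{-d/4}$.
\end{proposition}

\begin{proof}
We may assume that $|\Psi|\le1$. Let $g_n=P^n\psi$ and $c_n=\bE g_n(0)$. By
stationarity $c_n=\bE(\rho_n\Psi)$. Suppose that $g_n(0)-c_n\prec n^{-\beta}$, as is
the case for $\beta=0$. With $m=\lfloor n/2\rfloor$,
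\[
|D_ig_n(0)|\le|D_iP^{n-m}(0,\cdot)|_1\ \max_{z\in B_{n+1}}|g_m(z)-c_m|
\prec n^{-1-\beta}.
\]
Lemma \ref{LmSens} now allows us to replace $\beta$ by $\min(d/4,\beta+1)$. After
finitely many steps we reach $\beta=d/4$.

For $n\le N\le2n$ we have $|g_N(0)-c_n|\le\max_{B_n}|g_n-c_n|$. Hence
$|c_N-c_n|\le C_\eps n^{-d/4+\eps}$, and $c_n$ converges at this rate.
\end{proof}

\begin{corollary}\label{CrRate}
For each fixed $A$, as $n\to\infty$ through even values,
\[
\zeta_n:=\max_{n\le k\le2An}\|(P^k-\brP^k)p_n\|_{(n)}\prec n^{-1/2}.
\]
\end{corollary}

\begin{proof}
Apply Proposition \ref{PrMix} with $\psi=b_i$. By \eqref{SoftLLN} the limit is zero.
Since $d\ge2$, we get $P^jb_i(0)\prec j^{-1/2}$. Consequently
$S(h)/\sqrt h\prec1$ as $n\to\infty$, uniformly in $h\le2n$, and the bound of Lemma
\ref{LmSmooth} is $\prec nm^{-3/2}$.

We use this with $k$ and $n/2$ in place of $n$ and $m$, at all starting points
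$x\in B_{3An}$. Since $p_n=\brP^{n/2}p_{n/2}$ and $p_{n/2}\le Cn^{-d/2}$,
\[
\max_{n\le k\le2An}\ \max_{x\in B_{3An}}|(P^k-\brP^k)p_n(x)|\prec n^{-(d+1)/2}.
\]
For $|x|\le n^{1/2+\eps}$ the weight in the norm costs at most $Cn^{(d+2)\eps}$. For
larger $|x|$, both $P^kp_n(x)$ and $\brP^kp_n(x)$ are $O(e^{-cn^{2\eps}})$ by
\eqref{Azuma}, and they vanish outside $B_{3An}$.
\end{proof}

\section{Local Limit Theorem.}
\label{ScLLT}

\begin{proof}[Proof of Theorem \ref{ThLLT}(a),(b)]
Let $w_n=v_n-\rho_np_n$. This function has zero sum, and for even $n$ it is supported
in $\Lambda\cap B_n$. For $N\ge n$,
\begin{equation}\label{Deco}
v_N=\rho_np_N+\rho_n(P^{N-n}-\brP^{N-n})p_n+P^{N-n}w_n .
\end{equation}
Take $N=An$ and apply Lemma \ref{LmStep}(a) to $w_n$. W.o.p.\ we obtain
$v_{An}=(\rho_n+\alpha)p_{An}+h$, where
\[
\|h\|_{(An)}\le C_*A^{-1/2}\|w_n\|_{(n)}+A^{d/2}\rho_n\zeta_n .
\]
Since $w_{An}=h-\big(\sum_xh(x)\big)p_{An}$, we have
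$\|w_{An}\|_{(An)}\le C\|h\|_{(An)}$ with $C$ independent of $A$. By Proposition
\ref{PrHeat} and Corollary \ref{CrRate}, $\rho_n\zeta_n\prec n^{-1/2}$.

Fix a small $\eps>0$ and take $A$ so large that $CC_*\le A^\eps$. Then w.o.p.
\[
\|w_{An}\|_{(An)}\le A^{-1/2+\eps}\|w_n\|_{(n)}+n^{-1/2+\eps}.
\]
Let $n=A^k$. We iterate this inequality over the scales $A^j$ with $\eps k\le j<k$,
using \eqref{Trivial} on the first of them. The result is that w.o.p.\
$\|w_n\|_{(n)}\le n^{-1/2+C\eps}$. Here and below, the constant in the exponent
depends only on $d$.

For an arbitrary large $N$, choose $n=A^k$ with $2n\le N<2An$. By \eqref{Deco},
\eqref{Norms} and Corollary \ref{CrRate}, w.o.p.
\[
\|v_N-\rho_np_N\|_{(N)}\le N^{-1/2+C\eps}.
\]
Summing over the sites gives $|\rho_N-\rho_n|\le CN^{-1/2+C\eps}$. By
\eqref{Trivial}, both bounds hold in every $L^p$ as well, up to a constant factor.
Taking $N=An$ shows that $\rho_{A^k}$ converges geometrically in $L^p$ to a limit
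$\rho(0)$. The bounds for general $N$ then show, since $\eps$ is arbitrary, that
\begin{equation}\label{Final}
\rho_N-\rho(0)\prec N^{-1/2},\qquad\|v_N-\rho(0)p_N\|_{(N)}\prec N^{-1/2}.
\end{equation}

By the Borel--Cantelli lemma $\rho_N\to\rho(0)$ almost surely, and
$\bE\rho(0)=\lim_N\bE\rho_N=1$. The other $\rho(y)$ are obtained by translation.
Summing the identity $P^{n+1}(x,y)=\sum_zP^n(x,z)P(z,y)$ over $x$ and letting
$n\to\infty$ gives $\rho P=\rho$. This proves (a).

Applying \eqref{Final} at all $y\in B_{2n}$, we see that \eqref{LLT} holds w.o.p.\
for all $x\in B_n$ and these $y$. For the other $y$ its left side vanishes. So the
last $n$ for which \eqref{LLT} fails has finite moments of all orders. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThLLT}(c)]
Let $E_n(y)=P^n(0,y)-\rho(y)p_n(y)$ and
\[
J_i(y)=\rho(y+e_i)P(y+e_i,y)-\rho(y-e_i)P(y-e_i,y).
\]
Using $\rho P=\rho$, and then the bound \eqref{Kernel} on $D_ip_n$, we get
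\begin{align}
E_{n+1}(y)-E_nP(y)&=\sum_z\rho(z)P(z,y)\big(p_n(z)-p_{n+1}(y)\big)\notag\\
&=\frac12\sum_iJ_i(y)\big(p_n(y+e_i)-p_n(y-e_i)\big)
+O\big(\rho(y)n^{-d/2-1}\big).\label{Sharp}
\end{align}

Suppose that all the $J_i$ vanish almost surely. Then $\rho(0)\omega_0(i)$ is
invariant under $\tau_{2e_i}$, and so it is constant. Summing over $i$ shows that
$\rho(0)=1$, so $\omega_0$ is constant, contrary to the assumption.

Hence for some $i$ and $c>0$ the event $\{|J_i(0)|\ge c,\ \rho(0)\le1/c\}$ has
positive probability. By the ergodic theorem for $\tau_{2e_i}$, almost surely for all
large $n$ it occurs at a site $y=te_i$ with $\sqrt n\le t\le2\sqrt n$ and $t-n$ odd.
At this site the terms of the sum in \eqref{Sharp} with index other than $i$ vanish by
symmetry. By \eqref{ClassLLT}, the remaining term has absolute value at least
$c'n^{-(d+1)/2}$. The left side of \eqref{Sharp} is at most
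$\max|E_{n+1}|+d\max|E_n|$ in absolute value, and (c) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThMix}]
If $\Psi$ depends on finitely many sites, the result follows from Proposition
\ref{PrMix}, Theorem \ref{ThLLT}(a) and the Borel--Cantelli lemma. In general,
summing \eqref{LLT} over $y$ gives
\[
\EXP_0\Psi(\tau_{X_n}\omega)=\sum_yp_n(y)\rho(y)\Psi(\tau_y\omega)+O(n^{-1/2+\eps}).
\]
The shifts by $\Lambda$ are ergodic. So almost surely the averages of
$\rho(y)\Psi(\tau_y\omega)$ over each coset of $\Lambda$, in the dilation by $\sqrt n$
of any fixed cube, tend to $\bE(\rho(0)\Psi)$. The averages of $\rho$ over the boxes
$B_R$ are bounded, so by \eqref{Kernel} the sites with $|y|>L\sqrt n$ contribute
$O(1/L)$ to the sum. On the remaining sites we approximate $p_n$ by step functions
using \eqref{ClassLLT}. Letting $n\to\infty$ and then $L\to\infty$ gives the result.
\end{proof}

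\begin{proof}[Proof of Theorem \ref{ThBE}]
Taking expectations in \eqref{Final}, and using stationarity and $\bE\rho(0)=1$, we get
\[
\sum_y|\bE P^n(0,y)-p_n(y)|\le C_\eps n^{-1/2+\eps}.
\]
Let $V\subset\Z^d$ be non-random. Lemma \ref{LmSens} with $\psi=1_V$ and $\beta=0$
gives $P^n(0,V)-\bE P^n(0,V)\prec n^{-1/2}$. Thus
\[
P^n(0,V)-p_n(V)\prec n^{-1/2}\quad\text{uniformly in }V.
\]
Half-spaces cut out only polynomially many different subsets of $B_n$, so the same
bound holds for the supremum over half-spaces. It remains to apply the Borel--Cantelli
lemma, and the classical Berry--Esseen theorem to the projections of the homogenized
walk on unit vectors. The steps of these projections are bounded by $1$ and have
variance at least $\min_ia_i$, so the constant is uniform.
\end{proof}

\appendix
\section{Two walkers can meet.}
\label{AppMeet}

Connectivity of non-elliptic balanced environments is studied in detail in
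\cite{BD, BCDG}. We need only the following fact.

\begin{lemma}\label{LmMeet}
There is a constant $L_0$ such that the following holds with probability tending to
$1$ as $r\to\infty$. For all $y,z\in Q=[0,r)^d\cap\Z^d$ with $y-z\in\Lambda$, and all
$n\ge L_0r$, there are two paths of length $n$ and of positive probability which start
at $y$ and $z$, stay in $Q+B_{L_0r}$, and have the same endpoint.
\end{lemma}

\begin{proof}
Given $\omega$, choose axes $\iota(x)$ independently, with laws $\omega_x$. Then
$\omega_x(\iota(x))>0$. Under the joint law the $\iota(x)$ are i.i.d., and each axis
has positive probability.

Divide $\Z^d$ into the layers $\{x_d=\mathrm{const}\}$, and define a path from any
starting point as follows. When the path starts or enters a layer, we fix signs
$\epsilon_i$, $i<d$: we take $\epsilon_i=-1$ if its $i$-th coordinate is positive and
$\epsilon_i=1$ otherwise. From a site $x$ of this layer the path moves by
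$\epsilon_ie_i$ if $\iota(x)=i<d$, and by $e_d$ if $\iota(x)=d$.

Within a layer the path is monotone in each coordinate, so it never revisits a site.
Hence the numbers of steps made in different layers are i.i.d.\ and geometric. The
number $N_i$ of steps along the axis $i<d$ in one layer also has a geometric law, which
does not depend on the entrance point, and $N_i>0$ with positive probability. If the
$i$-th coordinate is $u$ on entering a layer, then its absolute value on entering the
next one is $\big||u|-N_i\big|$. For small $\lambda>0$,
\begin{equation}\label{Drift}
\bE e^{\lambda||u|-N_i|}\le e^{\lambda|u|}\,\bE e^{-\lambda N_i}+\bE e^{\lambda N_i}
\le\gamma e^{\lambda|u|}+C,\qquad\gamma<1 .
\end{equation}

Consider the paths from $y$ and $z$. From layer $r$ on, their entrance points
$(u,u')\in\Z^{d-1}\times\Z^{d-1}$ form a homogeneous Markov chain, for which the
diagonal is absorbing. By \eqref{Drift}, the function
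$W=\sum_{i<d}(e^{\lambda|u_i|}+e^{\lambda|u_i'|})$ satisfies a geometric drift
condition towards a finite set, and its mean at layer $r$ is at most $Ce^{\lambda r}$.

The diagonal is accessible from every state. Indeed, let $u\ne u'$ and, say,
$u_i\ne0$. With positive probability $\iota=i$ at $u$, while $\iota=d$ at $u'$ and at
$u-\mathrm{sgn}(u_i)e_i$. In this case $\sum_j(|u_j|+|u_j'|)$ decreases by one. This can
be repeated until $u=u'$.

It follows (see \cite[Chapter 15]{MT}) that the number $T$ of layers needed to reach the
diagonal satisfies $\bE e^{cT}\le Ce^{\lambda r}$. After the paths have merged, each new
pair of layers has a fixed positive probability of providing sites $x$ and $x+e_d$ on the
common path with $\iota(x)=\iota(x+e_d)=d$. So if $L_0$ is large, then with probability
at least $1-Ce^{-cr}$ both paths reach such a site $x$ in fewer than $L_0r$ steps.

The two numbers of steps have the same parity, because $y-z\in\Lambda$. We extend both
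paths to length $n$ by moving back and forth between $x$ and $x+e_d$. They then end at
the same site. A union bound over the at most $r^{2d}$ pairs $(y,z)$ completes the proof.
\end{proof}

\end{document}
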